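\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide,times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ms}{\mathrm{ms}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\bg}{\mathrm{beg}}
\newcommand{\en}{\mathrm{end}}

\begin{document}

\title{A PTAS for weighted flow time in any $p$-norm,\\ and hardness on two machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the preemptive scheduling of jobs with release times, processing times, and weights, where the objective is the weighted $p$-norm $(\sum_j w_jF_j^p)^{1/p}$ of the flow times. On one machine, a polynomial time approximation scheme (PTAS) is known for $p=1$. For every other fixed $p$, the best known ratio in polynomial time is a constant larger than $2$, due to Armbruster, Rohwedder, and Wiese (SOSA 2024).

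We give a deterministic PTAS for every $0<p<\infty$, with no assumption on the size of the input numbers. In the range $p\ge1$ its exponent does not depend on $p$, which may even be part of the input. The main new tool replaces the exponentially many partial solutions of a dynamic program by a polynomial family that dominates them exactly in their loads and approximately in their cost.

We also show that the result does not extend to constantly many machines. For $p>1$ it is NP-hard to achieve any constant ratio on two identical machines without migration, or on two unrelated machines with migration. For every $p>0$, including $p=1$, and polynomially bounded input numbers, a polynomial time $O(1)$-approximation on two identical machines without migration would decide 3-SAT with $N$ clauses in time $2^{O(\sqrt{N\log N})}$.
\end{abstract}

\section{Introduction}

The flow time of a job measures how long its owner has to wait for it. Formally, an instance consists of a set $J$ of $n$ jobs, where job $j$ has a processing time $p_j\in\N$, a release time $r_j\in\N_0$, and a weight $w_j\in\N$. A job cannot run before its release, and it may be preempted and resumed at no cost. If $j$ completes at time $C_j$, its \emph{flow time} is $F_j:=C_j-r_j$. For a given $0<p<\infty$ we want to minimize $(\sum_j w_jF_j^p)^{1/p}$. The case $p=1$ is the classical weighted flow time problem. Larger values of $p$ penalize schedules in which a few jobs wait very long.

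On a single machine, the case $p=1$ is well understood. Batra, Garg, and Kumar~\cite{BGK} obtained a constant ratio in pseudopolynomial time, and a reduction of Feige, Kulkarni, and Li~\cite{FKL} made the running time polynomial. Rohwedder and Wiese~\cite{RW} lowered the ratio to $2+\varepsilon$, and Armbruster, Rohwedder, and Wiese~\cite{ARW23} gave a PTAS. The last two results also rely on~\cite{FKL}, and this reduction is known only for $p=1$.

For general $p$, Armbruster, Rohwedder, and Wiese~\cite{ARW24} designed a dynamic program (DP) that avoids this reduction. For fixed $p$ it runs in polynomial time and has ratio
\[
\Big(2^p+\frac{4^p}{4^p-3^p}\Big)^{1/p}+\varepsilon .
\]
This exceeds $2$ for every $p$, and the exponent of the running time grows linearly in $p$. To our knowledge, no better ratio has been obtained in polynomial time for any fixed $p\neq1$. The same paper contains a quasi-polynomial time approximation scheme (QPTAS) for constantly many unrelated machines, with or without migration, provided that the input numbers are quasi-polynomially bounded. Its authors point out that no polynomial time $O(1)$-approximation is known already for two machines. This raises two questions. Is there a PTAS for every $p$ on one machine? And is there one for every constant number of machines?

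\subsection{Our contribution}

We answer the first question positively (Theorem~\ref{thm:ptas}). For $p\ge1$ our running time is $N^{2^{O(1/\varepsilon^2)}}$, where $N$ is the length of the binary input, including $p$. For $p<1$ it is polynomial for each fixed $p$ and $\varepsilon$. Solving the problem exactly is strongly NP-hard for all $p<1$ and all integers $p\ge1$~\cite{LLLR,MPS}. The algorithm needs only that the cost of each job grows at least like a fixed power of its flow time (Theorem~\ref{thm:general}).

We build on three ideas from earlier work. As in~\cite{RW}, we use a randomly shifted hierarchical grid and let each job pay separately in different intervals of the grid. As in~\cite{ARW23}, we summarize the effect of earlier jobs on an interval by a constant number of backlog values. As in~\cite{ARW24}, we index the DP by cost and store a latest starting time.

The obstacle is that the third idea optimizes \emph{one} exact number per cost value, whereas a ratio of $1+\varepsilon$ requires several backlog values at once. These values cannot simply be rounded: for $p>1$, polynomially many jobs can enforce a deadline with exponential precision (Section~\ref{sec:hard}). We show that rounding becomes possible relative to a suitable reference solution. If two partial solutions have nearly the same distance from this reference, then postponing $O_\varepsilon(1)$ cheap jobs in one of them makes it at least as good as the other in every backlog value. We pay for these jobs with the most expensive jobs of the partial solution. We also split the recursion at exactly those expensive jobs, so that no job pays twice (Lemma~\ref{lem:family}).

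Our answer to the second question is negative. Let $p>1$. On two identical machines without migration, it is NP-hard to achieve the ratio $n^{1-1/p-\delta}$ for any $\delta>0$. On two unrelated machines with migration, it is NP-hard to achieve any constant ratio (Theorem~\ref{thm:np}). Hence, in both settings, the QPTAS of~\cite{ARW24} needs its assumption on the input numbers, unless NP has quasi-polynomial time algorithms.

For small input numbers, that QPTAS makes NP-hardness unlikely. We give a subexponential reduction instead, valid for every $p>0$: a polynomial time $O(1)$-approximation on two identical machines without migration would decide 3-SAT with $N$ clauses in time $2^{O(\sqrt{N\log N})}$ (Theorem~\ref{thm:subexp}).

Some cases remain open. With migration, we do not settle identical machines, or unrelated machines for $p\le1$. On one machine, we do not know whether the exponent can be kept bounded as $p\to0$.

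\subsection{Other related work}

The general scheduling problem allows an arbitrary monotone cost function for each job. Bansal and Pruhs~\cite{BP} approximate it within $O(\log\log P)$ in polynomial time, where $P$ is the ratio of the extreme processing times. For quasi-polynomially bounded processing times, the ratio $2+\varepsilon$ is achievable in quasi-polynomial time~\cite{ARW25}. The algorithm in~\cite{BGK} also covers $p>1$ in pseudopolynomial time. For $p=1$, the first QPTASs are due to Chekuri and Khanna~\cite{CK} on one machine and to Bansal~\cite{Bansal} on constantly many machines without migration. If the number of machines is part of the input, super-constant hardness is known for schedules without migration; see~\cite{BK} and the references there.

\section{Approximation scheme for single machine}\label{sec:ptas}

We index the jobs by $J=\{1,\dots,n\}$ so that $r_1\le\dots\le r_n$, and we set $T:=r_n+\sum_jp_j$. For $S\subseteq J$ we write $\vol(S):=\sum_{j\in S}p_j$ and $S_{\ge s}:=\{j\in S:j\ge s\}$. Our algorithm chooses deadlines and then applies the earliest-deadline-first rule (EDF).

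\begin{lemma}[see, e.g., \cite{BP}]\label{lem:edf}
Deadlines $d_j>r_j$ can be met on one machine if and only if $\vol(\{j:s\le r_j,\ d_j\le t\})\le t-s$ for all $s\le t$. In that case EDF meets them.
\end{lemma}

We solve a more general problem. Let $\alpha\in(0,1]$, and suppose that each job has a cost function $f_j:(0,\infty)\to[0,\infty)$ with
\begin{equation}\label{eq:growth}
f_j(x)\le (x/y)^\alpha f_j(y)\qquad\text{for all }0<x\le y.
\end{equation}
In particular, $f_j$ is non-decreasing. Let $\varepsilon>0$ with $L:=1/\varepsilon\in\N$. We assume that we can evaluate $\min\{f_j(x),7\}$ at rational points up to an additive error of $\varepsilon/(2n)$. Our algorithm either fails or returns a schedule with
\begin{equation}\label{eq:goal}
\sum_{j}f_j\big(F_j/(1+\varepsilon)\big)\le1+5\varepsilon .
\end{equation}
We will show that it does not fail if some schedule $\OPT$ satisfies $\sum_jf_j(F_j^{\OPT})\le1$.

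\subsection{Intervals and plans}

Let $\kappa:=\lceil8(L+1)/(\alpha\varepsilon)\rceil$ and $K:=2^\kappa$. We try all \emph{offsets}
\[
\sigma\in\{0,\dots,\kappa-1\},\qquad\theta\in\{0,\tfrac1{K-1},\dots,\tfrac{K-2}{K-1}\}.
\]
Fix such a pair. For each length $\lambda=2^\sigma K^\ell$ with $\ell\in\Z$, the points $\lambda(\Z+\theta)$ cut the real line into half-open intervals $I=[\bg(I),\en(I))$. These partitions are nested, because $K(m+\theta)\in\Z+\theta$ for all $m\in\Z$. Let $\lambda_{\max}$ be the smallest such length above $KT$, and let $\lambda_{\min}$ be the largest one that is at most $1/(L+1)$.

The \emph{root} is the interval of length $\lambda_{\max}$ that contains $0$. It contains $[0,T]$, since $\theta=0$ or $\theta\ge1/(K-1)$. Its subintervals form a $K$-ary tree whose \emph{leaves} have length $\lambda_{\min}$. The children of an inner interval $I$ are $I_1,\dots,I_K$, from left to right.

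Let $o(I):=\bg(I)-L\cdot\len(I)$. For a job released by time $o(I)$, all completion times in $I$ give the same flow time up to a factor of $1+\varepsilon$. For an inner interval $I$ we have $o(I)<o(I_1)<\dots<o(I_K)$, and we define
\[
J_i(I):=\{j:o(I)<r_j\le o(I_i)\},\qquad J(I):=J_K(I).
\]
For a leaf $Q$ let $J^Q:=\{j:r_j\le o(Q)\}$. Since $o(\cdot)$ is negative at the root, we have the following property.
\begin{itemize}
\item[(P)] The sets $J_i(I)$ with $Q\subseteq I_i$, taken from the root downwards, partition $J^Q$ into consecutive (possibly empty) blocks of jobs.
\end{itemize}

The \emph{options} of a job $j\in J(I)$ in $I$ are $0$ and all $i$ with $j\in J_i(I)$. An \emph{assignment} $x$ for $I$ selects an option $x_j$ for each $j\in J(I)$. Intuitively, option $i>0$ buys the right to finish as late as $\en(I_i)$. The jobs in
\[
S_i(x):=\{j\in J_i(I):x_j<i\}
\]
have not bought this right for $I_i$, so we reserve time for them before $I_i$.

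Option $0$ has cost $c_j(0):=0$. For an option $i>0$ we compute a cost $c_j(i)\in\N_0$ with
\begin{equation}\label{eq:cost}
\frac\varepsilon n\,c_j(i)\ \le\ \min\Big\{f_j\Big(\frac{\en(I_i)-r_j}{1+\varepsilon}\Big),7\Big\}\ \le\ \frac\varepsilon n\,(c_j(i)+2).
\end{equation}
We suppress the dependence on $I$ and write $c(x):=\sum_jc_j(x_j)$.

For sets of jobs $S\subseteq R$ we define
\[
\ms(S,R):=\max_{s\in R}\big(r_s+\vol(S_{\ge s})\big),
\]
which is $-\infty$ if $R=\emptyset$. This is the first time by which all jobs in $R$ are released and all jobs in $S$ can be finished. If $R$ is split into consecutive blocks $R_1,\dots,R_h$, then
\begin{equation}\label{eq:concat}
\ms(S,R)=\max_{g}\Big(\ms(S\cap R_g,R_g)+\sum_{g'>g}\vol(S\cap R_{g'})\Big).
\end{equation}

\begin{definition}
A \emph{plan} consists of one assignment for each inner interval, and its cost is the sum of their costs. For a leaf $Q$, let $S^Q\subseteq J^Q$ be the union of the sets $S_i(x)$ over all pairs $(I,i)$ with $Q\subseteq I_i$, where $x$ is the assignment for $I$. The plan is \emph{feasible} if $\ms(S^Q,J^Q)\le\bg(Q)$ for every leaf $Q$.
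\end{definition}

We search for a feasible plan of cost at most $B_{\max}:=\lfloor(1+\varepsilon)^2n/\varepsilon\rfloor$.

\subsection{A small family of assignments}

By (P) and~\eqref{eq:concat}, an assignment $x$ for $I$ affects feasibility only through its $2K$ \emph{loads}
\[
a_i(x):=\vol(S_i(x)),\qquad b_i(x):=\ms(S_i(x),J_i(I)),\qquad i=1,\dots,K,
\]
and decreasing a load never hurts. We say that $y$ \emph{dominates} $x$ if no load of $y$ exceeds the corresponding load of $x$. The next lemma shows that a small error in a load can be repaired with a single job.

\begin{lemma}\label{lem:repair}
Let $\emptyset\ne R\subseteq J$, let $\rho_s\in\mathbb R$ for $s\in R$, and let $\varphi(S):=\max_{s\in R}(\rho_s+\vol(S_{\ge s}))$ for $S\subseteq R$. Let $S,S'\subseteq R$ and $S^0\subseteq S\cap S'$ satisfy
\[
\varphi(S')-\varphi(S^0)\le(1+1/n)\big(\varphi(S)-\varphi(S^0)\big).
\]
Then $\varphi(S')\le\varphi(S)$, or there is a job $j\in S'\setminus S^0$ with $\varphi(S'\setminus\{j\})\le\varphi(S)$.
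\end{lemma}
\begin{proof}
Let $g:=\varphi(S)-\varphi(S^0)\ge0$, so that $\varphi(S')\le\varphi(S)+g/n$. Suppose that $\varphi(S')>\varphi(S)$, and let $s\in R$ be the largest index with $\rho_s+\vol(S'_{\ge s})>\varphi(S)$. Since $\rho_s+\vol(S^0_{\ge s})\le\varphi(S^0)$, the set $(S'\setminus S^0)_{\ge s}$ has volume greater than $g$. Hence it contains a job $j$ with $p_j>g/n$. Removing $j$ lowers the term of every index $s'\le s$ by $p_j$, and thus below $\varphi(S)$. The terms of the indices $s'>s$ are at most $\varphi(S)$ by the choice of $s$.
\end{proof}

The lemma applies to $b_i$ with $\rho_s=r_s$, and to $a_i$ with $\rho_s=0$. It leads to our main tool.

\begin{lemma}\label{lem:family}
For each inner interval $I$ we can compute, in time $(n+\log T)^{K^{O(1)}}$, a set $\F(I)$ of assignments with the following property. Every assignment $x$ for $I$ is dominated by some $y\in\F(I)$ with $c(y)\le(1+\varepsilon)c(x)$.
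\end{lemma}
\begin{proof}
A \emph{range} is a set $R\subseteq J(I)$ of consecutive jobs. An assignment on $R$ selects options only for the jobs in $R$, and its loads are defined with $J_i(I)\cap R$ in place of $J_i(I)$. If $J_i(I)\cap R=\emptyset$, then $a_i$ and $b_i$ are constant and we ignore them. In order of increasing $|R|$, we construct sets $\F(R)$ such that
\begin{itemize}
\item[($*$)] every assignment $x$ on $R$ is dominated by some $y\in\F(R)$ with $c(y)\le(1+\varepsilon)c(x)$ and $\max_jc_j(y_j)\le\max_jc_j(x_j)$.
\end{itemize}
Then we set $\F(I):=\F(J(I))$.

\emph{Construction.} Let $k:=2K/\varepsilon$. If $|R|<k$, then $\F(R)$ contains all assignments on $R$. Otherwise, we carry out the following steps for every set $P\subseteq R$ of $k$ \emph{pivots} and every choice of options for them.

Let $c^*$ be the smallest cost of a chosen option. The \emph{reference assignment} $z$ uses the chosen options on $P$ and gives every other job its largest option of cost at most $c^*$. The pivots cut $R\setminus P$ into ranges $R_0,\dots,R_k$, some of which may be empty. A \emph{candidate} is an assignment $y$ on $R$ that agrees with $z$ on $P$, restricts to a member of $\F(R_g)$ on each $R_g$, and satisfies $c_j(y_j)\le c^*$ for all $j\notin P$.

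Every candidate has $y\le z$ entrywise, and hence $S_i(z)\subseteq S_i(y)$ for all $i$. Thus, for each load $\varphi$, the \emph{gap} $\varphi(y)-\varphi(z)$ is an integer between $0$ and $T$. Two candidates have the same \emph{type} if, for each load, their gaps are both zero or both lie in the same interval $[(1+1/n)^h,(1+1/n)^{h+1})$ with $h\in\N_0$. For each type that occurs, we select a cheapest candidate $y'$. We add to $\F(R)$ every assignment that arises from $y'$ by replacing at most $2K$ entries by those of $z$.

\emph{Proof of ($*$).} Let $|R|\ge k$, and let $x$ be an assignment on $R$. Take as pivots $k$ jobs with the largest costs $c_j(x_j)$, with their options in $x$. All other jobs cost at most $c^*$ in $x$. On each $R_g$, replace $x$ by the member of $\F(R_g)$ given by induction. The result $y$ is a candidate. It dominates $x$ by~\eqref{eq:concat}, and
\[
c(y)\le\sum_{j\in P}c_j(x_j)+(1+\varepsilon)\sum_{j\notin P}c_j(x_j).
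\]

Let $y'$ be the selected candidate of the type of $y$. For each of the loads $a_i$ and $b_i$, apply Lemma~\ref{lem:repair} with $S=S_i(y)$, $S'=S_i(y')$, and $S^0=S_i(z)$. If it returns a job $j$, then $y'_j<i\le z_j$. Hence $j\notin P$, and replacing $y'_j$ by $z_j$ removes $j$ from $S_i(y')$. This replacement increases no load and raises the cost by at most $c^*$.

Making all these replacements together gives an assignment $y''\in\F(R)$ that dominates $y$, and hence $x$. Its cost is
\[
c(y'')\le c(y)+2Kc^*=c(y)+\varepsilon kc^*\le c(y)+\varepsilon\sum_{j\in P}c_j(x_j)\le(1+\varepsilon)c(x).
\]
Finally, $y''$ agrees with $x$ on $P$, and its other entries cost at most $c^*$. This proves ($*$).

\emph{Running time.} There are at most $(n(K+1))^k$ choices of pivots with options. Each has $O(n\log(2T))^{2K}$ types, and each type contributes at most $(n+1)^{2K}$ assignments. As $k\le2K^2$, we get $|\F(R)|\le(n+\log T)^{K^{O(1)}}$, regardless of the depth of the recursion. A candidate combines members of $k+1$ such sets, and there are $O(n^2)$ ranges. The bound follows.
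\end{proof}

\subsection{Dynamic programming table}

A \emph{partial plan} for an interval $I$ selects an assignment from $\F(I')$ for each inner interval $I'\subseteq I$. We define its \emph{latest starting time} $\tau$ recursively. If $I$ is a leaf, then $\tau:=\bg(I)$. Otherwise, let $x$ be the assignment for $I$, let $\tau_1,\dots,\tau_K$ be the values for the children, and set
\begin{equation}\label{eq:tau}
\tau:=\begin{cases}\min_i\big(\tau_i-a_i(x)\big)&\text{if }b_i(x)\le\tau_i\text{ for all }i,\\-\infty&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{lem:tau}
A partial plan for the root is a feasible plan if and only if $\tau>-\infty$.
\end{lemma}

Call $I$ \emph{trivial} if it is a leaf or if no job satisfies $o(I)<r_j<\en(I)$. In a trivial interval there is nothing to decide: its only partial plan has cost $0$ and $\tau=\bg(I)$. We create a DP-cell $(I,B)$ for each non-trivial interval $I$ and each $B\in\{0,\dots,B_{\max}\}$. It stores a partial plan for $I$ that maximizes $\tau$ among those of cost at most $B$. Such a partial plan exists, since by Lemma~\ref{lem:family} every family contains an assignment of cost $0$.

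We fill the table from short intervals to long ones. For a cell $(I,B)$ we enumerate all $x\in\F(I)$ and all $B_1,\dots,B_K\in\N_0$ with $c(x)+\sum_iB_i\le B$. We combine $x$ with the partial plans stored in the cells $(I_i,B_i)$, using the unique partial plan for a trivial child, and we keep the best combination. This is correct because~\eqref{eq:tau} is non-decreasing in each $\tau_i$.

If $\tau=-\infty$ in the cell $(\text{root},B_{\max})$ for all offsets, the algorithm fails. Otherwise we have found a feasible plan. We let $d_j$ be the largest value $\en(I_{x_j})$ over all intervals $I$ whose assignment $x$ has $x_j>0$, and we output the EDF schedule for these deadlines.

\subsection{Feasibility}

The options of one job in different intervals need not be consistent with each other. This causes no harm, since we keep only the latest deadline that the job has bought.

\begin{lemma}\label{lem:feasible}
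For a feasible plan of cost at most $B_{\max}$, every deadline $d_j$ is defined, EDF meets all of them, and the resulting schedule satisfies~\eqref{eq:goal}.
\end{lemma}

\subsection{Approximation ratio}

When we translate $\OPT$ into a plan, a job may pay in many intervals. For random offsets, all but one of these payments are small in expectation. This argument follows the approach of~\cite{RW}.

\begin{lemma}\label{lem:exists}
If $\sum_jf_j(F^{\OPT}_j)\le1$, then for some offsets there is a feasible plan of cost at most $(1+\varepsilon)n/\varepsilon$.
\end{lemma}

Replace each assignment of this plan by the dominating assignment from Lemma~\ref{lem:family}. The plan stays feasible, and its cost is at most $B_{\max}$. By Lemma~\ref{lem:tau}, the algorithm does not fail.

\subsection{Running time}

There are fewer than $\kappa K$ pairs of offsets. The tree has $O(\log(2T))$ levels, and on each level a job makes at most $L+1$ intervals non-trivial. For each such interval we compute $\F(I)$ and combine its members with $(B_{\max}+1)^{K+1}$ tuples of budgets. Since $K=2^{O(1/(\alpha\varepsilon^2))}$, we obtain the following.

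\begin{theorem}\label{thm:general}
Suppose that the cost functions satisfy~\eqref{eq:growth}. With $(n+\log T)^{2^{O(1/(\alpha\varepsilon^2))}}$ steps and function evaluations, the algorithm either fails or returns a schedule that satisfies~\eqref{eq:goal}. It does not fail if some schedule has $\sum_jf_j(F_j)\le1$.
\end{theorem}

\begin{theorem}\label{thm:ptas}
Let $\alpha,\varepsilon\in(0,1]$. There is a deterministic algorithm that, given the jobs and a rational $p\ge\alpha$, computes a $(1+\varepsilon)$-approximation for minimizing $(\sum_jw_jF_j^p)^{1/p}$ on a single machine with preemptions. On inputs of length $N$ it runs in time $N^{2^{O(1/(\alpha^3\varepsilon^2))}}$.
\end{theorem}
\begin{proof}
Let $\varepsilon':=1/\lceil14/(\alpha\varepsilon)\rceil$. The optimal value $V^*$ lies between $1$ and $T(\sum_jw_j)^{1/\alpha}$. For $V=1,1+\varepsilon',(1+\varepsilon')^2,\dots$ we apply Theorem~\ref{thm:general} with accuracy $\varepsilon'$ to $f_j(x):=w_j(x/V)^p$, until it returns a schedule. These functions satisfy~\eqref{eq:growth}. We can evaluate $\min\{f_j(x),7\}$ accurately enough in polynomial time by first computing $\ln w_j+p\ln(x/V)$ to polynomially many bits.

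The algorithm succeeds once $V\ge V^*$, so we stop with $V\le(1+\varepsilon')V^*$. By~\eqref{eq:goal}, the value of our schedule is at most
\[
(1+\varepsilon')(1+5\varepsilon')^{1/p}\,V\le e^{7\varepsilon'/\alpha}V^*\le e^{\varepsilon/2}V^*\le(1+\varepsilon)V^*.\qedhere
\]
\end{proof}

With $f_j(x):=(w_jx/V)^p$, the same argument gives a PTAS for the $p$-norm of the vector $(w_jF_j)_{j\in J}$.

\section{Hardness for multiple machines}\label{sec:hard}

In this section $p$ is a fixed rational number. On unrelated machines, job $j$ has a processing time $p_{ij}\in\N\cup\{\infty\}$ on machine $i$. Without migration, each job runs on one machine only. With migration, one unit of time on machine $i$ completes a $1/p_{ij}$ fraction of $j$, and a job never runs on two machines at once.

In our reductions we specify the weights indirectly. Each job gets an integral \emph{due date} $\delta_j>r_j$ and a \emph{penalty} $\pi_j\in\N$. The \emph{normalized cost} of a schedule is
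\[
\sum_j\pi_j\Big(\frac{F_j}{\delta_j-r_j}\Big)^p .
\]
A job that is \emph{late}, i.e., has $C_j>\delta_j$, contributes more than $\pi_j$. A job that is not late contributes at most $\pi_j(C_j/\delta_j)^p$. With $\Delta:=\max_j\delta_j$ we set $w_j:=\lceil\pi_j(\Delta/(\delta_j-r_j))^p\rceil$. Then $\sum_jw_jF_j^p$ lies between $\Delta^p$ and $2\Delta^p$ times the normalized cost. Hence a $c$-approximation for the $p$-norm is a $2c^p$-approximation for the normalized cost.

Streams of short jobs are a standard way to block a machine in lower bounds for flow time. We let the jobs shrink towards the end of the stream, so that few jobs block an exponentially long interval.

\begin{lemma}\label{lem:barrier}
For integers $0\le s<t$ and $M\ge2$ there is a set of at most $2M\ln t+1$ jobs with due date $t$, called a \emph{barrier} for $[s,t]$, with the following properties. The intervals $[r_j,r_j+p_j)$ are disjoint subsets of $[s,t]$ of total length more than $t-s-M$, and each job has $p_j\le(t-r_j)/M$.
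\end{lemma}
\begin{proof}
Start with $r:=s$. While $t-r\ge M$, release a job of size $\lfloor(t-r)/M\rfloor$ at time $r$ and increase $r$ by this size. Each step multiplies $t-r$ by at most $1-1/(2M)$.
\end{proof}

If each barrier job runs immediately, it contributes at most $\pi_jM^{-p}$. For $p>1$ and large $M$, the whole barrier is therefore almost free. On the other hand, taking $M$ units of time away from it makes one of its jobs late. We use this for reductions from \textsc{Partition} and \textsc{Set Cover}.

\begin{theorem}\label{thm:np}
Let $p>1$ and $0<\delta<1-1/p$. Unless $\mathrm P=\mathrm{NP}$, no polynomial time algorithm for minimizing $(\sum_jw_jF_j^p)^{1/p}$ achieves
\begin{itemize}
\item[(a)] the ratio $n^{1-1/p-\delta}$ on two identical machines without migration, or
\item[(b)] a constant ratio on two unrelated machines with migration.
\end{itemize}
\end{theorem}

Next we consider arbitrary $p>0$ and small input numbers. A single instance of \textsc{Partition} is then easy. Instead, we spread a formula over $d$ deadlines, each of which checks $O(N/d)$ clauses through the digits of the processing times. The release times force these checks to refer to the same truth assignment.

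\begin{lemma}\label{lem:deadlines}
Given a 3-CNF formula with $N$ clauses and an integer $2\le d\le N$, we can construct in polynomial time $O(N)$ jobs with integral release times, processing times, and deadlines such that
\begin{itemize}
\item the deadlines take values $e_1<\dots<e_d\le N^{O(1)}2^{O(N/d)}$, and all jobs are released before $e_1$,
\item the deadlines can be met on two identical machines without migration if and only if the formula is satisfiable.
\end{itemize}
\end{lemma}

We enforce each of the $d$ deadlines by a stream of unit jobs that is $N^{O(1)}$ times longer than the previous one. This gives an instance of size $2^{O(N/d+d\log N)}$, and we choose $d$ to balance the two terms.

\begin{theorem}\label{thm:subexp}
Let $p>0$. Consider minimizing $(\sum_jw_jF_j^p)^{1/p}$ on two identical machines without migration, where all input numbers are at most $2n^{p+1}$. If there is an $O(1)$-approximation algorithm with polynomial running time, then 3-SAT with $N$ clauses can be decided in time $2^{O(\sqrt{N\log N})}$. If there is one with running time $n^{o(\log n/\log\log n)}$, then it can be decided in time $2^{o(N)}$.
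\end{theorem}

On these instances, the QPTAS of~\cite{ARW24} runs in time $n^{O(\log n)}$ for fixed $\varepsilon$. Under the Exponential Time Hypothesis~\cite{IPZ}, this exponent would be optimal up to a factor of $O(\log\log n)$. We state the theorem without that hypothesis because a refutation of it has been announced (see the references in~\cite{Jansen}), which we have not examined. The first conclusion of the theorem is much stronger than the mere failure of the hypothesis.

\begin{thebibliography}{99}

\bibitem{ARW23} A.~Armbruster, L.~Rohwedder, and A.~Wiese. A PTAS for minimizing weighted flow time on a single machine. In \emph{Proceedings of STOC}, pages 1335--1344, 2023. See also: Minimizing weighted flow time. \emph{Journal of the ACM}, 73(3), article 19, 2026.

\bibitem{ARW24} A.~Armbruster, L.~Rohwedder, and A.~Wiese. Simpler constant factor approximation algorithms for weighted flow time -- now for any $p$-norm. In \emph{Proceedings of SOSA}, 2024. arXiv:2308.06209.

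\bibitem{ARW25} A.~Armbruster, L.~Rohwedder, and A.~Wiese. A $(2+\varepsilon)$-approximation algorithm for the general scheduling problem in quasipolynomial time. arXiv:2511.16536, 2025.

\bibitem{Bansal} N.~Bansal. Minimizing flow time on a constant number of machines with preemption. \emph{Operations Research Letters}, 33(3):267--273, 2005.

\bibitem{BK} N.~Bansal and J.~Kulkarni. Minimizing flow-time on unrelated machines. In \emph{Proceedings of STOC}, 2015. arXiv:1401.7284.

\bibitem{BP} N.~Bansal and K.~Pruhs. The geometry of scheduling. \emph{SIAM Journal on Computing}, 43(5):1684--1698, 2014.

\bibitem{BGK} J.~Batra, N.~Garg, and A.~Kumar. Constant factor approximation algorithm for weighted flow time on a single machine in pseudo-polynomial time. In \emph{Proceedings of FOCS}, pages 778--789, 2018.

\bibitem{CK} C.~Chekuri and S.~Khanna. Approximation schemes for preemptive weighted flow time. In \emph{Proceedings of STOC}, pages 297--305, 2002.

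\bibitem{DS} I.~Dinur and D.~Steurer. Analytical approach to parallel repetition. In \emph{Proceedings of STOC}, pages 624--633, 2014.

\bibitem{FKL} U.~Feige, J.~Kulkarni, and S.~Li. A polynomial time constant approximation for minimizing total weighted flow-time. In \emph{Proceedings of SODA}, pages 1585--1595, 2019.

\bibitem{IPZ} R.~Impagliazzo, R.~Paturi, and F.~Zane. Which problems have strongly exponential complexity? \emph{Journal of Computer and System Sciences}, 63(4):512--530, 2001.

\bibitem{Jansen} K.~Jansen. Precedence constraint scheduling on a fixed number of machines. arXiv:2611.09392, 2026.

\bibitem{LLLR} J.~Labetoulle, E.~L. Lawler, J.~K. Lenstra, and A.~H.~G. Rinnooy Kan. Preemptive scheduling of uniform machines subject to release dates. In \emph{Progress in Combinatorial Optimization}, pages 245--261, 1984.

\bibitem{MPS} B.~Moseley, K.~Pruhs, and C.~Stein. The complexity of scheduling for $p$-norms of flow and stretch. In \emph{Proceedings of IPCO}, 2013. arXiv:1301.0793.

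\bibitem{RW} L.~Rohwedder and A.~Wiese. A $(2+\varepsilon)$-approximation algorithm for preemptive weighted flow time on a single machine. In \emph{Proceedings of STOC}, pages 1042--1055, 2021.

\bibitem{Schaefer} T.~J. Schaefer. The complexity of satisfiability problems. In \emph{Proceedings of STOC}, pages 216--226, 1978.

\end{thebibliography}

\appendix

\section{Omitted proofs in Section~\ref{sec:ptas}}

\subsection{Proof of Lemma~\ref{lem:tau}}

Consider a partial plan for $I$. For a leaf $Q\subseteq I$ let $R:=\{j:o(I)<r_j\le o(Q)\}$, and let $S\subseteq R$ be the union of the sets $S_i(\cdot)$ on the path from $I$ to $Q$. We claim that a real number $\beta$ satisfies $\beta\le\tau$ if and only if
\begin{equation}\label{eq:unroll}
\max\{\beta+\vol(S),\ \ms(S,R)\}\le\bg(Q)\qquad\text{for every leaf }Q\subseteq I.
\end{equation}
This is clear if $I$ is a leaf. Otherwise, let $x$ be the assignment for $I$ and let $\beta_i:=\max\{\beta+a_i(x),b_i(x)\}$. By~\eqref{eq:tau}, we have $\beta\le\tau$ exactly if $\beta_i\le\tau_i$ for all $i$. By~\eqref{eq:concat}, for $Q\subseteq I_i$ the left side of~\eqref{eq:unroll} has the same value for $(I,\beta)$ as for $(I_i,\beta_i)$. The claim follows by induction.

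At the root we have $R=J^Q$ and $S=S^Q$. Thus~\eqref{eq:unroll} holds for some real $\beta$ if and only if the plan is feasible. \qed

\subsection{Proof of Lemma~\ref{lem:feasible}}

We use two facts about a job $j$ and a leaf $Q$.
\begin{itemize}
\item[(i)] If $r_j+1\le\en(Q)$, then $j\in J^Q$. Indeed, $o(Q)=\en(Q)-(L+1)\lambda_{\min}\ge\en(Q)-1$.
\item[(ii)] If $j\in J^Q\setminus S^Q$, then $d_j$ is defined and $d_j\ge\en(Q)$. Indeed, by (P) there is a pair $(I,i)$ with $Q\subseteq I_i$ and $j\in J_i(I)$, and the assignment for $I$ has $x_j\ge i$.
\end{itemize}
Given $j$, let $Q$ be the leaf with $\bg(Q)<r_j+p_j\le\en(Q)$. By (i) we have $j\in J^Q$. If $j$ were in $S^Q$, then $\ms(S^Q,J^Q)\ge r_j+p_j>\bg(Q)$, which contradicts feasibility. So by (ii), the deadline $d_j$ is defined and $d_j\ge r_j+p_j$.

Next we check the condition of Lemma~\ref{lem:edf}. Suppose that $A:=\{j:s\le r_j,\ d_j\le t\}$ is non-empty, and let $j_0$ be its first job. It suffices to show that $r_{j_0}+\vol(A)\le t$. This is clear for $t\ge T$. Otherwise $t$ lies in a leaf $Q$. Every $j\in A$ has $r_j+1\le d_j\le t<\en(Q)$, so (i) and (ii) give $A\subseteq S^Q$. Hence
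\[
r_{j_0}+\vol(A)\le\ms(S^Q,J^Q)\le\bg(Q)\le t.
\]

Finally, the plan pays for the option that defines $d_j$. By~\eqref{eq:cost},
\[
\sum_j\min\Big\{f_j\Big(\frac{d_j-r_j}{1+\varepsilon}\Big),7\Big\}\le\frac\varepsilon n(B_{\max}+2n)\le(1+\varepsilon)^2+2\varepsilon\le1+5\varepsilon<7 .
\]
So no term is truncated. Since $F_j\le d_j-r_j$, inequality~\eqref{eq:goal} follows. \qed

\subsection{Proof of Lemma~\ref{lem:exists}}

Let $C_j$ and $F_j$ refer to $\OPT$. For an inner interval $I$ and $j\in J(I)$, let $x_j$ be the largest option $i>0$ with $\bg(I_i)<C_j$, and let $x_j:=0$ if there is none.

This plan is feasible. Let $Q$ be a leaf. Each $j\in S^Q$ has $C_j\le\bg(I_i)\le\bg(Q)$ for some interval $I_i\supseteq Q$. For $s\in J^Q$ we have $r_s\le\bg(Q)$, and $\OPT$ processes all jobs of $S^Q_{\ge s}$ during $[r_s,\bg(Q)]$. Hence $r_s+\vol(S^Q_{\ge s})\le\bg(Q)$.

Now fix a job $j$. Its \emph{payment} in $I$ is $(\varepsilon/n)c_j(x_j)$. For each $I$ with $j\in J(I)$, let $U(I)$ be the union of the children $I_i$ with $j\in J_i(I)$. This is an interval that ends at $\en(I)$, and by (P) these intervals are pairwise disjoint. If $x_j>0$ in $I$, then $U(I)$ begins before $C_j$. Therefore, at most one interval $I$ has both $x_j>0$ and $\en(I)>C_j$. For this interval and $i=x_j$, the inequality $r_j\le o(I_i)$ gives
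\[
\en(I_i)-r_j\le(1+\varepsilon)(\bg(I_i)-r_j)\le(1+\varepsilon)F_j .
\]
So the payment there is at most $f_j(F_j)$. By~\eqref{eq:growth}, all other payments of $j$ sum to at most $Z_jf_j(F_j)$, where
\[
Z_j:=\sum_{I:\ j\in J(I),\ \en(I)\le C_j}\Big(\frac{\en(I)-r_j}{F_j}\Big)^\alpha .
\]

Choose $\sigma$ and $\theta$ independently and uniformly at random. We show that $\mathbb E[Z_j]\le\varepsilon$. Let $\lambda=2^m$ with $m\in\Z$. The tree has intervals of length $\lambda$ with probability at most $1/\kappa$, and this event is independent of $\theta$. Let $\mu:=(L+1)\lambda$ and $\xi:=\min\{F_j,\mu\}$. If $I$ has length $\lambda$ and appears in $Z_j$, then $o(I)<r_j\le o(I_K)$ and $\en(I)\le C_j$ imply
\[
\mu/K\le\en(I)-r_j\le\xi .
\]
In particular, we may assume that $\xi\ge\mu/K$, and thus $\xi/\lambda\ge2/K\ge1/(K-1)$.

The point $\en(I)$ lies in $\lambda(\Z+\theta)\subseteq\frac{\lambda}{K-1}\Z$. Each point of the latter lattice belongs to $\lambda(\Z+\theta)$ with probability $1/(K-1)$. So the expected number of points of $\lambda(\Z+\theta)$ in $[r_j,r_j+\xi]$ is at most $\xi/\lambda+1/(K-1)\le2\xi/\lambda$. Hence the length $\lambda$ contributes to $\mathbb E[Z_j]$ at most
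\[
\frac1\kappa\cdot\frac{2\xi}\lambda\Big(\frac\xi{F_j}\Big)^\alpha=\frac{2(L+1)}\kappa\cdot\frac\xi\mu\Big(\frac\xi{F_j}\Big)^\alpha\le\frac{2(L+1)}\kappa\min\Big\{\frac{F_j}\mu,\frac\mu{F_j}\Big\}^\alpha .
\]
Summing over all $m\in\Z$ gives two geometric series with ratio $2^{-\alpha}$. As $1-2^{-\alpha}\ge\alpha/2$, we obtain $\mathbb E[Z_j]\le8(L+1)/(\alpha\kappa)\le\varepsilon$.

The expected total payment is therefore at most $(1+\varepsilon)\sum_jf_j(F_j)\le1+\varepsilon$. For some offsets the total payment is at most this value. \qed

\section{Omitted proofs in Section~\ref{sec:hard}}

\subsection{Proof of Theorem~\ref{thm:np}}

\paragraph{Part (a).} Consider a \textsc{Partition} instance of encoding length $N$, consisting of positive integers $v_1,\dots,v_q$ with sum $2A$. Let $M:=N^{\lceil2/\delta\rceil}$, $s:=2MA$, and $t:=Ms$. For each $i$ we release a job of size $2Mv_i$ at time $0$, and we add two copies of a barrier for $[s,t]$. All jobs have due date $t$ and penalty $1$. There are $n=O(MN)$ jobs.

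Suppose that the numbers can be split into two halves of sum $A$. Then each machine can finish one half by time $s$ and afterwards run one barrier. The normalized cost is at most $nM^{-p}$. So an algorithm with ratio $c=n^{1-1/p-\delta}$ returns a schedule of normalized cost at most
\[
2c^pnM^{-p}=2(n^{1-\delta}/M)^p=O(N^{-p}).
\]
For large $N$ this is less than $1$, so no job is late.

In a schedule without late jobs, the barriers leave less than $2M$ units of machine time in $[s,t]$ to the other jobs. Hence each machine receives less than $2M(A+1)$ units of these jobs, and their assignment to the machines splits the numbers into two halves of sum $A$. Thus the algorithm decides \textsc{Partition}.

\paragraph{Part (b).} We use that \textsc{Set Cover} has no polynomial time constant factor approximation unless $\mathrm P=\mathrm{NP}$ (see~\cite{DS}). Consider an instance with sets $u=1,\dots,q$ and elements $k=1,\dots,d$, where element $k$ lies in $m_k\ge1$ sets. Let $M\ge4(q+d)$ be an integer to be fixed later. We define
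\begin{align*}
x_u&:=M^{2(q-u+1)}, & s_u&:=d\sum_{u'<u}x_{u'}, & t_0&:=d\sum_{u}x_u,\\
y_k&:=4t_{k-1}, & t'_k&:=t_{k-1}+(m_k-1)y_k, & t_k&:=Mt'_k .
\end{align*}
We create the following jobs, where we write $(p_{1j},p_{2j})$ for the processing times.
\begin{itemize}
\item For each set $u$, a \emph{set job} with release time $s_u$, times $(dx_u,\infty)$, and due date $t_d$.
\item For each set $u$ and each of its elements $k$, a job $(u,k)$ with release time $s_u$, times $(x_u,y_k)$, and due date $t_k$.
\item A barrier for $[t_0,t_d]$ that can run only on machine 1, and for each $k$ a barrier for $[t'_k,t_k]$ that can run only on machine 2.
\end{itemize}
Set jobs have penalty $1$, and all other jobs have penalty $q$. As $\ln t_d=O((q+d)\log M)$, there are $n=O((q+d)^2M\log M)$ jobs. Since $p>1$, we can choose $M=(q+d)^{O(1)}$ with $nqM^{-p}\le1$.

Suppose that there is a cover with $h\ge1$ sets. For each $k$, select a set $u$ in the cover that contains $k$, and run $(u,k)$ on machine 1 during $[s_u,s_u+dx_u]$. Run the other $m_k-1$ jobs of element $k$ on machine 2 during $[t_{k-1},t'_k]$. Run all barrier jobs, and the set jobs outside the cover, immediately upon release. Each job so far contributes at most $qM^{-p}$. The set jobs of the cover run during $[t_d,t_d+t_0]$, and each of them contributes at most $2^p$ because $t_d\ge2t_0$. The normalized cost is at most $(2^p+1)h$.

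Conversely, consider a schedule of normalized cost $Z<q$. Then only set jobs are late, and at most $Z$ of them. We claim that their sets form a cover. If the set job of $u$ is not late, then it and the barrier leave less than
\[
d\sum_{u'>u}x_{u'}+M\le x_u\Big(\frac{2d}{M^2}+\frac1M\Big)\le\frac{x_u}{2q}
\]
units of time on machine 1 during $[s_u,t_d]$. So at most a $1/(2q)$ fraction of any job $(u,k)$ runs on machine 1. Suppose that this holds for all $m_k\le q$ sets that contain some element $k$. Then the jobs of $k$ need at least $m_k(1-\frac1{2q})y_k\ge(m_k-\frac12)y_k$ units of time on machine 2 before $t_k$. However, the barrier for $[t'_k,t_k]$ leaves them less than
\[
t'_k+M\le(m_k-1)y_k+2t_{k-1}=(m_k-\tfrac12)y_k,
\]
a contradiction.

Given a schedule, we output the sets of its late set jobs if they form a cover, and all $q$ sets otherwise. In both cases the cover has size at most the normalized cost. Hence a $c$-approximation for the $p$-norm yields a $2c^p(2^p+1)$-approximation for \textsc{Set Cover}. \qed

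\subsection{Proof of Lemma~\ref{lem:deadlines}}

\paragraph{Exact constraints.} We first apply a standard reduction to one-in-three satisfiability (cf.~\cite{Schaefer}). Treat every literal as a 0/1 variable, and require $a+\bar a=1$ for each pair of complementary literals. Replace each clause $a\vee b\vee c$ by
\[
\bar a+y_1+y_2=1,\qquad b+y_2+y_3=1,\qquad\bar c+y_3+y_4=1,
\]
with four new variables. These three constraints can be satisfied exactly if one of $a,b,c$ equals $1$. We obtain variables $u=1,\dots,q$ with $q=O(N)$, and between $3N$ and $6N$ constraints. Split the constraints into non-empty groups $k=1,\dots,d-1$ of size $O(N/d)$. The $h$-th constraint of a group gets the value $4^h$.

\paragraph{Items.} Each item $j$ has a column $u_j$, a row $k_j$, and a value $v_j$. For each occurrence of a variable $u$ in a constraint of group $k$, we create an item in column $u$ and row $k$ with the value of this constraint. Let $X_u$ be the total value of these items in column $u$. We add one extra item of value $X_u$ in column $u$ and row $d$. For $k<d$ let $Y_k$ be the total value of the constraints in group $k$. Let $V:=\sum_uX_u$ and $Y_d:=V-\sum_{k<d}Y_k$. We have $Y_d>0$, since every constraint has at least two variables.

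Call a set $S$ of items \emph{balanced} if it has value $X_u$ in each column $u$ and value $Y_k$ in each row $k$. The condition for column $u$ says that $S$ contains from this column either exactly the occurrences of $u$ or exactly the extra item. We read this as $u=1$ or $u=0$, respectively. Base-$4$ expansions are unique, so the condition for a row $k<d$ says that all constraints of group $k$ hold. The condition for row $d$ follows from the others. Hence a balanced set exists if and only if the formula is satisfiable.

\paragraph{Jobs.} For a set $S$ of items let $v(S):=\sum_{j\in S}v_j$ and $\ell(S):=\sum_{j\in S}v_j(u_j+k_j)$. Let $E$ be the value of $\ell$ on the set of all items, and define
\[
H:=E+1,\qquad E_2:=\sum_uuX_u+\sum_kkY_k,\qquad E_1:=E-E_2,\qquad P_i:=HV+E_i\quad(i=1,2).
\]
No target $X_u$ or $Y_k$ exceeds the total value of its column or row, so $0\le E_1,E_2<H$. Let
\[
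s_u:=H\sum_{u'<u}X_{u'},\qquad e_k:=P_1+1+E_2+H\sum_{k'\le k}Y_{k'} .
\]
Then $e_d=P_1+P_2+1\le N^{O(1)}2^{O(N/d)}$. Item $j$ becomes a job of size $v_j(H+u_j+k_j)$ with release time $s_{u_j}$ and deadline $e_{k_j}$. These jobs have total size $2HV+E=P_1+P_2$. We add two more jobs. Job $A$ has size $P_1+1$, release time $0$, and deadline $e_1$. Job $B$ has size $P_2+1$, release time $P_1$, and deadline $e_d$. All release times are at most $P_1<e_1$.

\paragraph{From a balanced set to a schedule.} Let $S$ be balanced, so that $\ell(S)=E_2$. Machine 1 processes the items outside $S$ in order of their columns. Those in the columns $u,\dots,q$ have total size at most $H\sum_{u'\ge u}X_{u'}+E_1=P_1-s_u$. So they all finish by time $P_1$, and $B$ runs during $[P_1,e_d]$. Machine 2 processes $A$ and then the items in $S$ in order of their rows. It finishes row $k$ by time $e_k$.

\paragraph{From a schedule to a balanced set.} The sizes of $A$ and $B$ sum to $e_d+1$, so they run on different machines. Let $S$ be the set of items on the machine of $A$. The total size of all jobs is $2e_d$, so each machine has load exactly $e_d$. This gives $Hv(S)+\ell(S)=HV+E_2$. As $0\le\ell(S),E_2<H$, we conclude that $v(S)=V$ and $\ell(S)=E_2$.

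The machine of $A$ finishes $A$ and its items in the rows $1,\dots,k$ by time $e_k$. Since $E_2<H$, these items have value at most $\sum_{k'\le k}Y_{k'}$. Together with $v(S)=V$, this yields
\begin{equation}\label{eq:rows}
v(\{j\in S:k_j\ge k\})\ge\sum_{k'\ge k}Y_{k'}\qquad(k=1,\dots,d).
\end{equation}
The other machine processes $B$ and its items in the columns $u,\dots,q$ during $[s_u,e_d]$. So these items have total size at most $P_1-s_u=H\sum_{u'\ge u}X_{u'}+E_1$, and hence value at most $\sum_{u'\ge u}X_{u'}$. Column $u'$ has total value $2X_{u'}$, so
\begin{equation}\label{eq:cols}
v(\{j\in S:u_j\ge u\})\ge\sum_{u'\ge u}X_{u'}\qquad(u=1,\dots,q).
\end{equation}
The sum of all inequalities~\eqref{eq:rows} and~\eqref{eq:cols} reads $\ell(S)\ge E_2$. This holds with equality, so each of them is tight. Taking differences of consecutive equations shows that $S$ is balanced. \qed

\subsection{Proof of Theorem~\ref{thm:subexp}}

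Let $c$ be the ratio of the given algorithm, and assume that $N$ is large. We apply Lemma~\ref{lem:deadlines} with $d:=\lceil\sqrt{N/\log N}\rceil$ and call the resulting $n_0=O(N)$ jobs \emph{main jobs}. Let $\gamma:=\min\{p,1/2\}$. We choose the smallest integers $\Gamma\ge2$ and $\Lambda\ge1$ with
\[
n_0(2/\Gamma)^p<\frac1{4c^p}\qquad\text{and}\qquad\Lambda^\gamma>16c^pd\,e_d\Gamma^d .
\]

We multiply the release times and sizes of the main jobs by $\Lambda$. At each deadline we insert a \emph{wall} $[s_k,t_k]$ into the time axis, where
\[
L_k:=\Lambda e_d\Gamma^k,\qquad s_k:=\Lambda e_k+\sum_{k'<k}L_{k'},\qquad t_k:=s_k+L_k .
\]
Note that $s_k\le2L_k/\Gamma$. At each integer time in $[s_k,t_k)$ we release two unit jobs with due date $t_k$ and penalty $1$. A main job with deadline $e_k$ gets due date $t_k$ and penalty $\Lambda$.

The instance has $n=n_0+2\sum_kL_k\ge t_d$ jobs. So all release times and sizes are at most $n$, and all weights are at most $2n^{p+1}$. Since $\Gamma=N^{O(1)}$, we have
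\[
\log n=O(N/d+d\log N)=O(\sqrt{N\log N}).
\]

Suppose that the formula is satisfiable. Take a schedule that meets all deadlines, scale it by $\Lambda$, and pause it during the walls, where each unit job runs immediately. A main job with deadline $e_k$ completes by time $s_k\le2t_k/\Gamma$. The unit jobs of wall $k$ contribute $2\sum_{i=1}^{L_k}i^{-p}\le4L_k^{1-\gamma}$. So the normalized cost is at most
\[
n_0\Lambda(2/\Gamma)^p+4d\,e_d\Gamma^d\Lambda^{1-\gamma}<\frac\Lambda{2c^p}.
\]
Hence the algorithm returns a schedule of normalized cost less than $\Lambda$.

In any such schedule no main job is late, and fewer than $\Lambda$ unit jobs are late. The unit jobs of a wall have exactly the volume that the two machines can process during this wall. Therefore, the machines spend less than $\Lambda$ units of time in total on main jobs inside the walls.

Now fix a machine, an original release time $s$, and an index $k$. Let $W$ be the original total size of the main jobs on this machine with release time at least $s$ and deadline at most $e_k$. They are processed during $[\Lambda s,t_k]$, of which $\Lambda(e_k-s)$ units lie outside the walls. Thus $\Lambda W<\Lambda(e_k-s)+\Lambda$, and by integrality $W\le e_k-s$. By Lemma~\ref{lem:edf}, the returned assignment of the main jobs to the machines allows all original deadlines to be met.

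So the formula is satisfiable if and only if the returned assignment has this property, which we can test with EDF. If the algorithm runs in polynomial time, the whole procedure takes time $n^{O(1)}=2^{O(\sqrt{N\log N})}$. If it runs in time $n^{o(\log n/\log\log n)}$, the procedure takes time $2^{o(N)}$, because $\log^2n/\log\log n=O(N)$. \qed

\end{document}
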